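# The sharp threshold and exact minimax risk for singular subspaces under heteroskedastic and dependent noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe an incoherent low-rank $n\times d$ matrix plus noise whose independent rows have arbitrary, unknown covariances $\Sigma_i\preceq\sigma^2I$. We determine the exact asymptotic minimax risk for estimating its column space. Nontrivial estimation becomes possible exactly at $\lambda_r^2=\sigma^2(n+\sqrt{nd})$, where $\lambda_r$ is the smallest signal singular value. Above a second explicit threshold, unknown heteroskedasticity and dependence cost nothing relative to white Gaussian noise. A new polynomial-time spectral estimator attains the whole risk curve without knowing $\sigma$, the $\Sigma_i$ or the signal strength, while HeteroPCA can fail completely up to $\sigma^2(n+2\sqrt{nd})$. We also prove an entrywise limit theorem down to the sharp threshold.

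## 1. Introduction

### 1.1 The model

We observe $X=M+E\in\mathbb R^{n\times d}$. The signal $M=U\Lambda V^\top$ is deterministic, with singular values $\lambda_1\ge\dots\ge\lambda_r>0$. Rows are written as column vectors: $x_i=m_i+e_i$ for $X$, and $U_i$ for $U$. Throughout, $r$ is fixed, $n\to\infty$, and $c_0n\le d\le n^{1/c_0}$ for a constant $c_0>0$.

**Assumption (N).** The $e_i$ are independent and centred, with covariances $\Sigma_i\preceq\sigma^2I$. For all $p\ge2$ and all matrices $A$,
$$\|e_i^\top Ae_i-\operatorname{tr}\Sigma_iA\|_{L^p}\le K_p\sigma^2\|A\|_F .$$

The constants $K_p$ are fixed and large enough to admit Gaussian noise. By the Hanson–Wright inequality, (N) covers the model of Agterberg, Lubberts and Priebe [1], in which $e_i$ is $\Sigma_i^{1/2}$ times a vector of independent subgaussian coordinates. The $\Sigma_i$ may all differ and need not commute. Put
$$\tau=\sigma^2(n+\sqrt{nd}),\qquad \alpha=\sigma^2n/\tau,\qquad\beta=\sigma^2\sqrt{nd}/\tau=1-\alpha .$$

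Fix $\kappa>1$ and a sequence $\mu=\mu_n\to0$ with $n\mu^2/\log n\to\infty$. Let $\mathcal P_n(\theta)$ be the class of models satisfying (N) and
$$\lambda_r^2\ge\theta\tau,\qquad\lambda_1\le\kappa\lambda_r,\qquad\max_i\|U_i\|\le\mu .$$
The quality of an estimator $\tilde U$ with orthonormal columns is its overlap
$$\operatorname{ov}(\tilde U)=r^{-1}\|\tilde U^\top U\|_F^2=1-r^{-1}\|\sin\Theta(\tilde U,U)\|_F^2 .$$

### 1.2 Previous results

*Unknown heteroskedastic noise.* Diagonal deletion [2, 3], HeteroPCA [4, 5] and Deflated HeteroPCA [6] attain optimal rates up to unspecified constants or logarithms. Their guarantees require $\lambda_r^2/\tau$ to be large or to diverge. With dependence within rows, [1] proves entrywise normality when $\lambda_r^2\gg\sigma^2d\log^2(n\vee d)$, and leaves limit theory at the scale $\sigma^2\sqrt{nd}$ open.

*Sharp results.* For white noise, PCA has the BBP transition at $\lambda^2=\sigma^2\sqrt{nd}$, with a known overlap above it [7]. Sharp extensions assume special structure, such as scalar or separable covariances [8], or independent entries with a known variance profile [9]. For independent entries with an unknown profile, recent work equalizes the noise [10] or estimates spike strengths by random splitting [11].

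To my knowledge, neither the sharp threshold nor the exact risk was known for unrestricted $\Sigma_i$.

### 1.3 The estimator

Let $K=XX^\top$. Choose integers $t=t_n\to\infty$ with $t\log t=o(\log(1/\mu))$. Give the rows independent uniform colours $\chi(i)\in\mathbb Z/t\mathbb Z$, and define
$$\vec K_{ij}=tK_{ij}\mathbf 1\{\chi(j)=\chi(i)+1\},\qquad \hat a_{ik}=(\vec K^kK)_{ii},$$
$$\hat D(z)=\operatorname{diag}\Big(z+\sum_{k=0}^{t-1}\hat a_{ik}z^{-k}\Big)_{i\le n},\qquad \hat H(z)=\hat D(z)-K .$$

Let $\hat\ell_1\ge\dots\ge\hat\ell_r$ be the $r$ largest positive roots of $\det\hat H(z)=0$, counted by the dimension of the kernel. Choose $\hat y_j\in\ker\hat H(\hat\ell_j)$ such that
$$\hat y_j^\top\hat D'(\hat\ell_j)\hat y_k=\hat\ell_j\delta_{jk}\quad\text{whenever }\hat\ell_j=\hat\ell_k. \tag{1}$$
The estimator $\hat U$ is an orthonormal basis for the columns of $\hat Y=(\hat y_1,\dots,\hat y_r)$. If the construction fails, the output is arbitrary.

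Since $z^{t-1}\hat H(z)$ is a monic matrix polynomial, this is one eigenvalue problem of size $tn$. The output $\hat U$ is invariant under rescaling of $X$. The case $t=1$ is diagonal deletion.

### 1.4 New results

**Theorem 1 (exact minimax risk).** Let $\rho_n(\theta)=0$ for $\theta\le1$, and
$$\rho_n(\theta)=\min\left\{1-\frac{\beta^2}{(\theta-\alpha)^2},\ \frac{\theta^2-\beta^2}{\theta^2+\alpha\theta}\right\}\qquad\text{for }\theta>1 .$$
For every fixed $\theta>0$,
$$\sup_{\tilde U}\ \inf_{\mathcal P_n(\theta)}\mathbb E\operatorname{ov}(\tilde U)=\rho_n(\theta)+o(1),$$
where the supremum is over all estimators. The estimator $\hat U$ attains this value for every $\theta$.

The second term in the minimum is the white-noise overlap of PCA. It is the smaller term exactly when $\theta(\theta-\alpha)^2\ge\beta^2(3\theta-\alpha)$, and in particular when $\theta\ge\sqrt3$. In that range white Gaussian noise is least favourable. If $d/n\to\infty$, both terms tend to $1-\theta^{-2}$, so the entire BBP curve survives arbitrary unknown covariances.

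For example, let $d=n$ and $\lambda_r^2\ge s\sigma^2n$. The minimax overlap is as follows.

| Signal strength | Minimax overlap |
|---|---|
| $s\le2$ | $0$ |
| $2<s\le(3+\sqrt5)/2$ | $1-(s-1)^{-2}$ |
| $s\ge(3+\sqrt5)/2$ | $1-s^{-1}$ |

For the entrywise result, rescale so that $\tau=1$. Put
$$\Sigma=\sum_i\Sigma_i,\qquad R(z)=(z-\Sigma)^{-1},\qquad S=\mathbb EX^\top X=M^\top M+\Sigma .$$
Let $\ell_1\ge\ell_2\ge\cdots$ be the eigenvalues of $S$, let $L=\operatorname{diag}(\ell_1,\dots,\ell_r)$, and let $W=(w_1,\dots,w_r)$ contain the leading eigenvectors. Define $r\times r$ matrices $\Omega_i$ by the linear system
$$(\Omega_i)_{jk}=\sum_{l=1}^n\operatorname{tr}\big(\Sigma_lR(\ell_j)\Sigma_iR(\ell_k)\big)\Big[n\,w_j^\top(m_lm_l^\top+\Sigma_l)w_k+(\Omega_l)_{jk}\Big].$$
When $\ell_r>1$, each trace is at most $1/(n\ell_r^2)$ in modulus, so the solution is unique. It is positive semidefinite by iteration and the Schur product theorem.

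**Theorem 2 (entrywise limit down to the threshold).** Assume (N), $\tau=1$, $\max_i\|U_i\|\le\mu$, $\lambda_1=O(1)$, and $\ell_r\ge1+\epsilon$ for a fixed $\epsilon>0$. The last condition holds if $\lambda_r^2\ge1+\epsilon$. Then $\hat\ell_j-\ell_j\to0$ in probability, and there is a random orthogonal matrix $O$ with the following property.

Let $i=i_n$ be deterministic, with $\|U_i\|=O(n^{-1/2})$. Suppose $e_i=\Sigma_i^{1/2}\varepsilon$, where $\varepsilon$ has independent standardized coordinates with bounded third absolute moments. Then the bounded-Lipschitz distance between the laws of
$$\sqrt n\,\big(O\hat Y_i-W^\top V\Lambda\,U_i\big)\qquad\text{and}\qquad \sqrt n\,W^\top e_i+g$$
tends to zero, where $g\sim N(0,\Omega_i)$ is independent of $e_i$.

The matrix $W^\top V\Lambda$ is a change of basis with bounded inverse. The term $W^\top e_i$ is the analogue of the leading term in [1], while $g$ is an additional fluctuation at weak signal. If $d/n\to\infty$, only $g$ remains.

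**Proposition 3 (standard methods miss the threshold).** Let $r=1$ and $\theta\tau\le(1-\epsilon)\sigma^2(n+2\sqrt{nd})$. There are Gaussian models in $\mathcal P_n(\theta)$ for which the SVD, diagonal deletion and every iterate of HeteroPCA have overlap exactly zero with probability tending to one.

Thus for $d=n$ and $s$ just below $3$, these methods have worst-case overlap $0$, while $\hat U$ guarantees almost $2/3$.

**Scope.** The rank and condition number are bounded. Theorem 2 concerns $\lambda_1^2=O(\tau)$, so it complements the strong-signal theorem of [1]. I do not construct an estimator of $\Omega_i$.

**Ideas and credit.** The matrix $\hat D$ estimates
$$D(z)=\operatorname{diag}\big(z+z\operatorname{tr}\Sigma_iR(z)\big)=\operatorname{diag}\Big(z+\sum_{k\ge0}z^{-k}\operatorname{tr}\Sigma_i\Sigma^k\Big).$$
This choice makes every diagonal entry of $(D(z)-EE^\top)^{-1}$ approximately $1/z$, whatever the covariances are. The individual $\Sigma_i$ cannot be estimated, but these traces can.

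The matrix $\hat H$ is an analogue of the Bethe Hessian [12], and equalizing resolvent diagonals also underlies the rescaling in [10]. Estimating traces by cycles follows Kong and Valiant [13], combined with colour coding [14]. The eigenvalue-counting device in Proposition 5 is due to Bai and Silverstein [15]; see [16] for related resolvent results. That removing noise can raise a threshold parallels [17].

## 2. Conventions

From now on $\tau=1$. Then
$$0\preceq\Sigma\preceq\alpha I,\qquad\sigma^2\le n^{-1},\qquad\sigma^2\sqrt d\le n^{-1/2},\qquad\sigma^2d\alpha=\beta^2 .$$
Since $D_i'(z)=1-\operatorname{tr}\Sigma_i\Sigma R(z)^2$, for $z>1$ we have
$$1-z^{-2}\le q(z):=1-\frac{\beta^2}{(z-\alpha)^2}\le D_i'(z)\le1. \tag{2}$$

Write $Z\prec a$, or $Z=O_\prec(a)$, if $\|Z\|_{L^p}\le C_{p,\delta}n^\delta a$ for all $p$ and all $\delta>0$, uniformly in the indices and parameters. "W.o.p." means that the failure probability is $O(n^{-C})$ for every $C$.

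We repeatedly use (N) conditionally on the other rows. We also use its consequence that $\|Ae_i\|$ has $L^p$ norm at most $C_p\sigma\|A\|_F$. Burkholder's inequality gives:

**(B)** If for every $k$ there is a variable $Z_k$ not depending on $e_k$ with $Z-Z_k\prec a_k$, then $Z-\mathbb EZ\prec(\sum_k a_k^2)^{1/2}$.

Finally, $\|e_i\|^2\prec\sigma^2d$. Applying the matrix Chernoff inequality [18] to the rows truncated at $\|e_i\|^2\le n^\delta\sigma^2d$ gives $\|E\|^2\prec\sigma^2(n+d)$. Hence
$$\sigma^2\|E\|^2\prec n^{-1}. \tag{3}$$

## 3. The noise resolvent

Fix $z_1>1$. For $z\ge z_1$ and $\operatorname{Im}\zeta>0$, put
$$H(z)=D(z)-EE^\top,\qquad G=(H(z)+\zeta)^{-1},\qquad T=I+E^\top GE .$$
A superscript $(i)$ means that row $i$ of $E$ and entry $i$ of $D$ are deleted, with the results padded by zeros. Let $\psi_i$ be the $i$th coordinate vector plus $G^{(i)}E^{(i)}e_i$. Schur's complement formula gives
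$$G_{ii}^{-1}=D_i+\zeta-e_i^\top T^{(i)}e_i,\qquad G=G^{(i)}+G_{ii}\psi_i\psi_i^\top, \tag{4}$$
$$T=T^{(i)}+G_{ii}T^{(i)}e_ie_i^\top T^{(i)},\qquad T-I=\sum_iG_{ii}e_ie_i^\top T^{(i)}. \tag{5}$$

Let $z_0=(1+z_1)/2$ and $\mathcal D=\{h\in\mathbb C^n:\min_i|h_i|\ge z_0\}$. For $h\in\mathcal D$, put $T_h=(I-\sum_k\Sigma_k/h_k)^{-1}$. If $\|A\|\le\sigma^2$, the resolvent identity gives
$$|\operatorname{tr}A(T_h-T_{\tilde h})|\le\frac{\beta^2}{(z_0-\alpha)^2}\|h-\tilde h\|_\infty\le z_0^{-2}\|h-\tilde h\|_\infty . \tag{6}$$

Consider the equations
$$h_i=D_i(z)+\zeta-\operatorname{tr}\Sigma_iT_h. \tag{7}$$
At $\zeta=0$ they are solved by $h=z\mathbf1$, for which $T_h=zR(z)$. By (6), there is $c=c(z_1)>0$ such that, for $|\zeta|<4c$, the right side is a contraction of the polydisc $\|h-z\mathbf 1\|_\infty\le(z_1-z_0)/2$. Its fixed point $h^*(\zeta)$ is analytic, is real for real $\zeta$, and equals $z\mathbf1+O(|\zeta|)$.

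**Lemma 4.** Let $|\zeta|\le3c$, $\operatorname{Im}\zeta\ge1/n$ and $1\le\Psi\le n^{1/20}$. Suppose that, uniformly in $i$ and $z\ge z_1$,
$$G_{ii}\prec\Psi,\qquad \operatorname{tr}|G^{(i)}|^4\prec n\Psi^4 .$$
Then, for deterministic $A$ with $\|A\|\le\sigma^2$,
$$\operatorname{tr}G-\sum_i\frac1{h_i^*}\prec\Psi^8,\qquad G_{ii}-\frac1{h_i^*}\prec\frac{\Psi^4}{\sqrt n},\qquad\operatorname{tr}A(T^{(i)}-T_{h^*})\prec\frac{\Psi^3}{\sqrt n}.$$

*Proof. Concentration.* By (3),
$$\sigma^2\|T^{(k)}\|_F\le\sigma^2\sqrt d+\sigma^2\|E\|^2\|G^{(k)}\|_F\prec\Psi n^{-1/2}.$$
Therefore (5) and (B) give
$$\operatorname{tr}A(T-T^{(k)})\prec\Psi^3/n,\qquad\operatorname{tr}A(T-\mathbb ET)\prec\Psi^3n^{-1/2}. \tag{8}$$
Put $h_k=\mathbb E[1/G_{kk}]$ and $\delta_k=1/G_{kk}-h_k$. By (4), (N) and (8),
$$\delta_k\prec\Psi^3n^{-1/2},\qquad h_k=D_k+\zeta-\operatorname{tr}\Sigma_k\mathbb ET+O_\prec(\Psi^3/n). \tag{9}$$

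*The mean.* Suppose for now that $h\in\mathcal D$, and let $\gamma_k=e_k^\top T^{(k)}Ae_k$. Cauchy–Schwarz gives $\gamma_k\prec\Psi/n$. Since $\|A\Sigma_k\|\le\sigma^2/n$, (N) and (8) give
$$\gamma_k-\mathbb E\gamma_k\prec\Psi^3n^{-3/2},\qquad\mathbb E\gamma_k=\operatorname{tr}A\Sigma_k\mathbb ET+O_\prec(\Psi^3n^{-2}).$$
Use $\mathbb E\delta_k=0$ and the exact expansion
$$G_{kk}=h_k^{-1}-h_k^{-2}\delta_k+h_k^{-2}G_{kk}\delta_k^2. \tag{10}$$
This yields $\mathbb E[G_{kk}\gamma_k]=h_k^{-1}\operatorname{tr}A\Sigma_k\mathbb ET+O_\prec(\Psi^8n^{-2})$. Summing over $k$ with (5), we obtain $\operatorname{tr}A(T_h^{-1}\mathbb ET-I)\prec\Psi^8/n$. As $\|T_h\|=O(1)$, we may replace $A$ by $AT_h$ to get
$$\operatorname{tr}A(\mathbb ET-T_h)\prec\Psi^8/n .$$
By (9), $h$ solves (7) with error $O_\prec(\Psi^8/n)$. By (6),
$$\|h-h^*\|_\infty\prec\Psi^8/n. \tag{11}$$

*Removing the supposition.* For fixed $n$ and $\zeta$, the vector $h$ is continuous in $z$ and lies in $\mathcal D$ for large $z$. For large $n$, (11) shows that whenever $h$ lies in $\mathcal D$, it lies in its interior. By connectedness, $h\in\mathcal D$ for all $z\ge z_1$. The second and third claims now follow from (6) and (8)–(11).

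*The trace.* Equations (10) and (11) give $\mathbb E\operatorname{tr}G=\sum_i1/h_i^*+O_\prec(\Psi^8)$. Put $B_k=E^{(k)\top}(G^{(k)})^2E^{(k)}$. Then $e_k^\top B_ke_k\prec\Psi^2$ and $\sigma^2\|B_k\|_F\prec\Psi^2n^{-1/2}$. By (4),
$$\operatorname{tr}G-\operatorname{tr}G^{(k)}=G_{kk}(1+e_k^\top B_ke_k)=h_k^{-1}(1+\operatorname{tr}\Sigma_kB_k)+O_\prec(\Psi^6n^{-1/2}).$$
The main term does not depend on $e_k$, so (B) gives $\operatorname{tr}G-\mathbb E\operatorname{tr}G\prec\Psi^6$. ∎

**Proposition 5.** W.o.p., $H(z)\succeq cI$ for all $z\ge z_1$. On this event $\sigma^2\|E\|^2\le C/n$.

*Proof.* Take the partial fraction expansion
$$f(s):=\prod_{k=1}^{11}\frac1{s^2+k^2}=-\sum_{k=1}^{11}b_k\operatorname{Im}\frac1{s+\mathrm ik}.$$
Expanding at infinity shows that $\sum_kb_kk^j=0$ for odd $j<21$.

Let $\eta=n^{-1/20}$ and let $x$ be real with $|x|\le2c$. The function $g(\zeta)=\sum_i1/h_i^*(\zeta)$ is analytic, bounded by $n$, and real on the real axis. Taylor expansion at $x$ therefore gives $\sum_kb_k\operatorname{Im}g(x+\mathrm ik\eta)=O(n\eta^{21})=O(1)$. Whenever Lemma 4 applies at these eleven points,
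$$\#\{\lambda\in\operatorname{spec}H(z):|\lambda+x|\le\eta\}\le C\sum_\lambda f\Big(\frac{\lambda+x}\eta\Big)=-C\eta\sum_kb_k\operatorname{Im}\operatorname{tr}G(x+\mathrm ik\eta)\prec\eta\Psi^8. \tag{12}$$

The lemma always applies with $\Psi=1/\eta$. Thus $G_{ii}\prec1$, and $H(z)$ has $O_\prec(\eta^{-8})$ eigenvalues in $[-2c,2c]$. By interlacing, for $|x|\le c$,
$$\operatorname{tr}|G^{(i)}|^4\le nc^{-4}+O_\prec(\eta^{-12})\prec n .$$
So for $|x|\le c$ the lemma applies with $\Psi=1$. The integer in (12) is then $O_\prec(\eta)$, hence zero w.o.p. Therefore, for each $z\ge z_1$, w.o.p. $H(z)$ has no eigenvalue in $[-c,c]$.

For a large constant $C$, w.o.p. $H(n^C)$ is positive definite. By (2), $H$ is increasing and 1-Lipschitz in $z$. Descend from $n^C$ to $z_1$ along a grid of mesh at most $c$, using a union bound. At each step the least eigenvalue stays positive, and hence exceeds $c$.

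Finally, $\|E\|^2\le\max_iD_i(z_1)\le C+\sigma^2d$, which gives the last claim. ∎

Now take $\zeta=\mathrm i/n$ and $z$ in a bounded subset of $[z_1,\infty)$. For deterministic $u\in\mathbb R^n$ and $v\in\mathbb R^d$ of bounded norm, put
$$y=G(u+Ev),\qquad\pi=v+E^\top y,\qquad\pi_0=zR(z)v .$$
Tildes refer to a second choice $(\tilde z,\tilde u,\tilde v)$. Write $R=R(z)$ and $\tilde R=R(\tilde z)$.

**Lemma 6.** Up to errors $O_\prec(n^{-1/2})$,
$$\tilde u^\top y=\tilde u^\top u/z,\qquad\tilde v^\top\pi=\tilde v^\top\pi_0,\qquad n(\pi-\pi_0)^\top\Sigma_i(\tilde\pi-\tilde\pi_0)=\omega_i,$$
where $\omega$ solves
$$\omega_i=\sum_k\operatorname{tr}(\Sigma_kR\Sigma_i\tilde R)\,\big[nu_k\tilde u_k+n\pi_0^\top\Sigma_k\tilde\pi_0+\omega_k\big].$$

*Proof.* By Proposition 5, $\|G^{(k)}\|\prec1$, and Lemma 4 applies with $\Psi=1$. In particular, $G_{kk}=1/z+O_\prec(n^{-1/2})$. Also $\sigma^2\|T^{(k)}\|\prec1/n$. Since $\|Ev\|\prec1$ for bounded $v$, both $\sigma\|\pi^{(k)}\|$ and $\sigma\|T^{(k)}\tilde v\|$ are $O_\prec(n^{-1/2})$.

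Let $\nu_k=|u_k|+|\tilde u_k|+n^{-1/2}$, so that $\sum_k\nu_k^2=O(1)$. By (4),
$$\phi_k:=u_k+e_k^\top\pi^{(k)}\prec\nu_k,\qquad y=y^{(k)}+G_{kk}\phi_k\psi_k,\qquad \pi=\pi^{(k)}+G_{kk}\phi_kT^{(k)}e_k. \tag{13}$$
In particular, $y_k=G_{kk}\phi_k$.

*Concentration.* Let $A$ be deterministic with $\|A\|=O(\alpha)$, so that $\|T^{(k)}A\|\prec1$. By (13) and (N), the following hold with errors $O_\prec(\nu_kn^{-1/2})$:
$$\tilde u^\top(y-y^{(k)})=u_k\tilde u_k/z,\qquad\tilde v^\top(\pi-\pi^{(k)})=0,$$
$$\pi^\top A\tilde\pi-\pi^{(k)\top}A\tilde\pi^{(k)}=\frac{u_k\tilde u_k}{z\tilde z}\operatorname{tr}\big(\Sigma_kT^{(k)}A\tilde T^{(k)}\big). \tag{14}$$
The last trace is $O_\prec(1)$. No right side depends on $e_k$. By (B), each of $\tilde u^\top y$, $\tilde v^\top\pi$ and $\pi^\top A\tilde\pi$ is within $O_\prec(n^{-1/2})$ of its mean.

*Means.* Let $\approx$ denote equality up to $O_\prec(n^{-1/2})$. First,
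$$\mathbb E\tilde u^\top y\approx z^{-1}\sum_k\tilde u_k\mathbb E\phi_k=\tilde u^\top u/z .$$
Next, $\pi-v=\sum_kG_{kk}\phi_ke_k$, so
$$\mathbb E\tilde v^\top(\pi-v)\approx z^{-1}\sum_k\tilde v^\top\Sigma_k\mathbb E\pi^{(k)}\approx z^{-1}\tilde v^\top\Sigma\,\mathbb E\pi .$$
Replacing $\tilde v$ by $zR\tilde v$ proves the second claim. For the third, (13) gives
$$(\pi-v)^\top A\tilde\pi=\sum_kG_{kk}\phi_k\big(e_k^\top A\tilde\pi^{(k)}+\tilde G_{kk}\tilde\phi_k\,e_k^\top A\tilde T^{(k)}e_k\big).$$
By (N) and Lemma 4, $e_k^\top A\tilde T^{(k)}e_k\approx\tilde z\operatorname{tr}(\Sigma_kA\tilde R)=O(1)$. Take expectations and remove the superscripts using (14):
$$\mathbb E(\pi-v)^\top A\tilde\pi\approx z^{-1}\mathbb E\pi^\top\Sigma A\tilde\pi+z^{-1}\sum_k\operatorname{tr}(\Sigma_kA\tilde R)\big(u_k\tilde u_k+\mathbb E\pi^\top\Sigma_k\tilde\pi\big).$$
Choose $A=nzR\Sigma_i$. Then the numbers $n\mathbb E\pi^\top\Sigma_i\tilde\pi-n\pi_0^\top\Sigma_i\tilde\pi_0$ solve the system for $\omega$ up to $O_\prec(n^{-1/2})$. That system is a contraction in the sup norm, with constant at most $z_1^{-2}$. Together with the second claim, this proves the third. ∎

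On the event of Proposition 5, setting $\zeta=0$ changes $G$ by $O(1/n)$. So Lemma 6 also holds at $\zeta=0$, with errors at most $n^{-1/2+\delta}$ w.o.p.

From now on $G(z)=H(z)^{-1}$, and $o(1)$ and $O(1)$ are understood in probability. Let $F=[U,EV]$, so that $\|F\|=O(1)$. Lemma 6 gives
$$F^\top G(z)F=\operatorname{diag}\big(z^{-1}I,\ V^\top\Sigma R(z)V\big)+o(1). \tag{15}$$
Both matrices have bounded first and second derivatives in $z$. Hence (15) holds uniformly on bounded subsets of $[z_1,\infty)$ and may be differentiated once.

## 4. Estimating the diagonal

**Lemma 7.** If $\|M\|=O(1)$ and $\max_i\|U_i\|\le\mu$, then
$$\sup_{z\ge z_1}\big(\|\hat D(z)-D(z)\|+\|\hat D'(z)-D'(z)\|\big)=o(1). \tag{16}$$
If $\|U_i\|=O(n^{-1/2})$, deleting row $i$ from the data changes the other entries of $\hat D$ and $\hat D'$ by $O_\prec(1/n)$, uniformly on $[z_1,\infty)$.

*Proof.* We have
$$\hat a_{ik}=x_i^\top\hat S_1\cdots\hat S_kx_i,\qquad\hat S_b=t\sum_{j:\chi(j)=\chi(i)+b}x_jx_j^\top .$$
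Given the colours, $x_i,\hat S_1,\dots,\hat S_k$ are independent. Let $S_b$ be the conditional mean of $\hat S_b$, and introduce the Hilbert norm $\|v\|_*^2=\alpha\|v\|^2+\|Mv\|^2$. Then $\|S_b\|\le Ct$ and $\|S_bv\|_*\le Ct\|v\|_*$.

By (N), $\|x_j\|_*$ is bounded in every $L^p$, and $\|e_j^\top v\|_{L^p}\le C_pn^{-1/2}\|v\|_*$. Also $\sum_j(m_j^\top v)^2\le\|v\|_*^2$. The Marcinkiewicz–Zygmund inequality, in Hilbert space for the first bound, therefore gives
$$\big\|\,\|\hat S_bv\|_*\big\|_{L^p}\le C_pt\|v\|_*,\qquad\|v^\top(\hat S_b-S_b)\tilde v\|_{L^p}\le C_ptn^{-1/2}\|v\|_*\|\tilde v\|_* . \tag{17}$$

Put $B=S_1\cdots S_k$. Each of the following errors has $L^p$ norm at most $(C_pt)^tn^{-1/2}$.

1. The error $\hat a_{ik}-x_i^\top Bx_i$. Replace the $\hat S_b$ by $S_b$ one at a time and use (17).
2. The error $x_i^\top Bx_i-m_i^\top Bm_i-\operatorname{tr}\Sigma_iB$. Use (N) and $\sigma^2\sqrt d\le n^{-1/2}$.
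3. The error $\operatorname{tr}\Sigma_i(B-\Sigma^k)$. Here $\|\Sigma_j\|_F\le n^{-1/2}$ and $\|M\|_F=O(1)$, so independence of the colours bounds $\|S_b-\Sigma\|_F$ by $C_pt$ in $L^p$. Now telescope and apply Cauchy–Schwarz.

Moreover, $|m_i^\top Bm_i|\le(Ct)^t\mu^2$. Our choice of $t$ gives $(C_pt)^{t+2}=\mu^{-o(1)}=n^{o(1)}$. A union bound therefore gives
$$\max_{i,\,k<t}|\hat a_{ik}-\operatorname{tr}\Sigma_i\Sigma^k|=o(t^{-2}).$$
Since $0\le\operatorname{tr}\Sigma_i\Sigma^k\le1$ for $k\ge1$, the tails of the series for $D$ and $D'$ tend to zero. This proves (16).

For $l\ne i$, deleting row $i$ changes $\hat a_{lk}$ either by zero or by $t(v^\top x_i)(x_i^\top\tilde v)$. Here $v$ and $\tilde v$ are products of the other $\hat S_b$ applied to $x_l$, so they are independent of $x_i$. Since $\|v^\top x_i\|_{L^p}\le C_p(\|U_i\|+n^{-1/2})\|v\|_*$ for fixed $v$, (17) proves the last claim. ∎

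## 5. The estimated vectors

**Proposition 8.** Assume (N), $\|M\|=O(1)$ and $\ell_r\ge1+\epsilon$, and put $z_1=1+\epsilon/2$. Construct $\hat Y$ from any continuously differentiable diagonal function $\hat D$ satisfying (16). Then the construction succeeds with probability tending to one, and $\hat\ell_j=\ell_j+o(1)$. Moreover, there is an orthogonal $O$ with $LO-OL=o(1)$ such that
$$U^\top\hat Y=\Lambda V^\top WO+o(1),\qquad\Lambda V^\top X^\top\hat Y=U^\top\hat YL+o(1),\qquad\hat y_j^\top D'(\ell_j)\hat y_j=\ell_j+o(1). \tag{18}$$

*Proof.* By passing to subsequences, we may assume that $\ell_1,\dots,\ell_r$ converge.

*The roots.* We have $\hat H=H-MX^\top-EM^\top+o(1)$. Put
$$N(z)=\Lambda V^\top R(z)V\Lambda,\qquad s(a)=G(z)(zUa+EV\Lambda a)\quad(a\in\mathbb R^r).$$
By (15), up to errors $o(\|a\|)$,
$$U^\top s(a)=a,\qquad\Lambda V^\top X^\top s(a)=zN(z)a,\qquad\hat H(z)s(a)=zU(I-N(z))a .$$
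Every vector is therefore uniquely of the form $s(a)+y$ with $U^\top y=0$. In these coordinates, the quadratic form of $\hat H(z)$ is
$$z\,a^\top(I-N(z))a+y^\top H(z)y+o(\|a\|^2+\|y\|^2).$$

By Schur complements, $I-N(z)$ and $z-S$ have the same number of negative eigenvalues, and
$$(I-N(z))^{-1}=I+\Lambda V^\top(z-S)^{-1}V\Lambda .$$
Thus, if $z$ stays away from $\operatorname{spec}S$, then with probability tending to one $\hat H(z)$ is nonsingular and has exactly $\#\{j:\ell_j>z\}$ negative eigenvalues.

By (2) and (16), the eigenvalues of $\hat H$ increase strictly on $[z_1,\infty)$. Also $\ell_{r+1}\le\alpha\le1$. So there are exactly $r$ roots in that interval, and $\hat\ell_j=\ell_j+o(1)$. Now (1) gives the last identity in (18), and $\|\hat y_j\|=O(1)$.

*The vectors.* Put $a_j=U^\top\hat y_j$ and $b_j=\Lambda V^\top X^\top\hat y_j$. The kernel equation reads
$$(\hat D(\hat\ell_j)-EE^\top)\hat y_j=Ub_j+EV\Lambda a_j. \tag{19}$$
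Hence $\hat y_j=G(\ell_j)(Ub_j+EV\Lambda a_j)+o(1)$. By (15),
$$b_j=\ell_ja_j+o(1),\qquad N(\ell_j)a_j=a_j+o(1).$$
It follows that $\hat w_j=R(\ell_j)V\Lambda a_j$ satisfies
$$\Lambda V^\top\hat w_j=a_j+o(1),\qquad S\hat w_j=\ell_j\hat w_j+o(1).$$

If $\ell_j$ and $\ell_k$ have different limits, this gives $\hat w_j^\top\hat w_k=o(1)$. Suppose instead that they have the same limit $\ell$. Then
$$\hat y_j^\top D'(\ell)\hat y_k=\ell\delta_{jk}+o(1).$$
When $\hat\ell_j=\hat\ell_k$, this follows from (1). Otherwise, divide the exact identity $\hat y_j^\top(\hat D(\hat\ell_j)-\hat D(\hat\ell_k))\hat y_k=0$ by $\hat\ell_j-\hat\ell_k$ and use (16).

On the other hand, $GD'G=-G'$, so differentiating (15) gives
$$\hat y_j^\top D'(\ell)\hat y_k=a_j^\top a_k+\hat w_j^\top\Sigma\hat w_k+o(1)=\ell\,\hat w_j^\top\hat w_k+o(1).$$
Thus $\hat W=(\hat w_j)$ satisfies $\hat W^\top\hat W=I+o(1)$ and $S\hat W=\hat WL+o(1)$. Since $\ell_r-\ell_{r+1}\ge\epsilon$, the polar factor $O$ of $W^\top\hat W$ satisfies $\hat W=WO+o(1)$ and $LO-OL=o(1)$. This proves (18).

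Finally, $W^\top M^\top MW\succeq L-\alpha I\succeq\epsilon I$, so $\hat Y$ has rank $r$ with probability tending to one. ∎

## 6. Proof of Theorem 1

### 6.1 The estimator attains the bound

Let $\theta>1$, and take any sequence of models in $\mathcal P_n(\theta)$. Increasing $\sigma$ preserves (N) and does not affect $\hat U$, $\alpha$ or $\beta$. So we may assume $\lambda_r^2=\theta\tau$ and $\tau=1$. Then $\|M\|^2\le\kappa^2\theta$ and $\ell_r\ge\theta$, so Lemma 7 and Proposition 8 apply.

Let $Q=M^\top M$, $a_j=U^\top\hat y_j$ and $P=(a_j^\top a_k)_{j,k}$. By (18), $P=(WO)^\top Q(WO)+o(1)$. We bound $P$ from below in two ways.

First, $\Sigma\preceq\alpha I$ gives $P\succeq L-\alpha I-o(1)$.

Second, $Q^2\succeq\theta Q$ and $(S-Q)^2=\Sigma^2\preceq\alpha(S-Q)$. Together these imply
$$SQ+QS-(\theta+\alpha)Q\succeq S^2-\alpha S .$$
Let $J=L-\frac{\theta+\alpha}2I$, so that $J\succeq\frac{\theta-1}2I$. Compressing the last inequality by $WO$ gives
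$$JP+PJ\succeq L(L-\alpha I)-o(1).$$
Since $P=\int_0^\infty e^{-sJ}(JP+PJ)e^{-sJ}\,ds$, we conclude that
$$P\succeq L(L-\alpha I)(2J)^{-1}-o(1).$$

Inverting both bounds gives
$$\frac1{(P^{-1})_{jj}}\ge\frac{\ell_j(\ell_j-\alpha)}{\min\{\ell_j,\ 2\ell_j-\theta-\alpha\}}-o(1).$$
The left side is the squared distance from $a_j$ to the span of the other $a_k$. So the Gram–Schmidt basis $o_1,\dots,o_r$ of $a_1,\dots,a_r$ satisfies $(o_j^\top a_j)^2\ge1/(P^{-1})_{jj}$.

By (2) and (18), $\|\hat y_j\|^2\le\ell_j/q(\ell_j)+o(1)$. Therefore
$$\|\hat U^\top U\|_F^2=\sum_j\|\hat U^\top Uo_j\|^2\ge\sum_j\frac{(o_j^\top a_j)^2}{\|\hat y_j\|^2}\ge\sum_j\varphi(\ell_j-\alpha)-o(1),$$
where, with $b=\theta-\alpha>\beta$,
$$\varphi(h)=\frac{h^2-\beta^2}{h\min\{h+\alpha,\ 2h-b\}}\qquad(h\ge b).$$

It remains to show that $\varphi\ge\rho:=\rho_n(\theta)$. By definition, $\rho=\min\{\varphi(b),\varphi(\theta)\}$.

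- For $h\ge\theta$, the function $\varphi(h)=(1-\beta^2/h^2)\,h/(h+\alpha)$ is increasing.
- For $b\le h\le\theta$, the inequality $\varphi(h)\ge\rho$ reads $1-2\rho+\rho b/h-\beta^2/h^2\ge0$. Its left side is concave in $1/h$ and nonnegative at both endpoints.

Hence $\operatorname{ov}(\hat U)\ge\rho-o(1)$ in probability. The overlap is bounded and the sequence of models was arbitrary, so the bound holds in expectation, uniformly over $\mathcal P_n(\theta)$.

### 6.2 No estimator does better

Let $\theta>1$, and fix $\vartheta>\theta$ and $s\in[0,1]$. Draw $V$ uniformly among $d\times r$ orthonormal frames. Independently, draw $Z\in\mathbb R^{n\times r}$ with independent $N(0,\vartheta/n)$ entries. Take $M=ZV^\top$, and Gaussian noise with
$$\Sigma_i=\sigma^2\big(I-(1-s)VV^\top\big).$$
We have $Z^\top Z=\vartheta I+o(1)$, and the rows of $Z$ have norm $O(\sqrt{\log n/n})$. So the model lies in $\mathcal P_n(\theta)$ with probability tending to one. The minimax overlap is therefore at most the Bayes overlap plus $o(1)$.

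Put $h=\vartheta-(1-s)\alpha$ and $Y=XV$. Given $V$, the rows of $X$ are independent $N(0,\sigma^2I+\frac hnVV^\top)$. We claim that
$$\sup_{\tilde U}\mathbb E\|\tilde U^\top Y\|_F^2=r(h+\alpha)(1-\beta^2/h^2)+o(1). \tag{20}$$

*PCA attains the supremum.* Work in an eigenbasis of $X^\top X$, with eigenvalues $\xi_1\ge\xi_2\ge\cdots$, and let $p_j=(VV^\top)_{jj}$. The posterior density of $V$ is proportional to $\exp(\gamma\sum_j\xi_jp_j)$ for some $\gamma>0$.

By invariance under sign changes, $\mathbb E[VV^\top\mid X]$ is diagonal. Swapping coordinates $j<k$ lowers the exponent by $\gamma(\xi_j-\xi_k)(p_j-p_k)$, so $\mathbb E[p_j-p_k\mid X]\ge0$. The leading eigenvectors of $\mathbb E[YY^\top\mid X]=X\,\mathbb E[VV^\top\mid X]X^\top$ are therefore the leading left singular vectors of $X$. These attain the supremum.

*The value for PCA.* Write $X=YV^\top+E(I-VV^\top)$. Given $(Y,V)$, this is a model satisfying (N), with signal $YV^\top$ and covariances $\sigma^2(I-VV^\top)$. In this model $\Sigma W=0$ and $\ell_j=h+\alpha+o(1)$, where $h+\alpha\ge\vartheta>1$. Its matrix $D(z)$ is scalar, with $D'(z)=q(z)+o(1)$.

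Apply Proposition 8 with $\hat D=D$. The $\hat y_j$ are then orthogonal leading eigenvectors of $K$. By (18), each has squared norm $\ell_j/q(\ell_j)+o(1)$, and its projection onto the column space of $Y$ has squared norm $\ell_j+o(1)$. The overlap of PCA with that space is thus $1-\beta^2/h^2+o(1)$. Since $\mathbb E\|Y^\top Y-(h+\alpha)I\|\to0$, this proves (20).

*Conclusion.* Gaussian regression gives $Z=\frac\vartheta{h+\alpha}Y+\Xi$. Here $\Xi$ is independent of $(X,V)$ and has independent centred entries of variance $O(1/n)$. Also $\mathbb E\|UU^\top-ZZ^\top/\vartheta\|\to0$. By (20), the Bayes overlap is
$$\frac\vartheta{h+\alpha}\Big(1-\frac{\beta^2}{h^2}\Big)+o(1).$$
The choices $s=0$ and $s=1$, followed by $\vartheta\downarrow\theta$, give the two terms of $\rho_n(\theta)$. One may let $s\downarrow0$ in place of $s=0$, so singular covariances are not needed.

If $\theta\le1$, then $\mathcal P_n(\theta)\supset\mathcal P_n(1+\delta)$ for every $\delta>0$. We have $\rho_n(1+\delta)\le2\delta/\beta$, and $\beta$ is bounded below. So the minimax overlap tends to zero. ∎

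## 7. Proof of Theorem 2

Proposition 8 gives the convergence of the $\hat\ell_j$ and the matrix $O$. Again assume that the $\ell_j$ converge. Then $O_{kj}=o(1)$ unless $\ell_j$ and $\ell_k$ have the same limit.

**Step 1: separating row $i$ from the other rows.** For a diagonal matrix $\Delta$, define the $d\times2r$ matrix
$$\Pi(\Delta)=[0,V]+E^{(i)\top}\big(\Delta^{(i)}-E^{(i)}E^{(i)\top}\big)^{-1}F^{(i)} .$$
Applying the identity $y_i=G_{ii}\phi_i$ to (19) gives
$$\hat Y_{ij}=\big(\ell_j^{-1}+o(1)\big)\Big[U_i^\top b_j+e_i^\top\Pi\big(\hat D(\hat\ell_j)\big)\binom{b_j}{\Lambda a_j}\Big]. \tag{21}$$
We claim that, if $\ell_j$ and $\ell_k$ have the same limit,
$$\sqrt n\,e_i^\top\Pi\big(\hat D(\hat\ell_j)\big)=\sqrt n\,e_i^\top\Pi\big(D(\ell_k)\big)+o(1)=O(1). \tag{22}$$

Let $\check D$ be computed without row $i$. We have $\|E^{(i)}e_i\|\prec1$, so by Lemma 7, replacing $\hat D$ by $\check D$ changes the left side of (22) by $o(1)$.

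Now condition on the colours and the other rows. With probability tending to one,
$$H^{(i)}(z_1)\succeq cI,\qquad\|F^{(i)}\|\le C,\qquad n\sigma^2\|E^{(i)}\|^2\le C,$$
and $\check D$ satisfies (16). Put $Z(z)=\sqrt n\,e_i^\top\Pi(\check D(z))$. The conditional second moments of $Z(z)$ and $Z'(z)$ are bounded. Integrating over a fixed interval that contains the roots gives
$$\|Z(\hat\ell_j)-Z(\ell_k)\|\le|\hat\ell_j-\ell_k|^{1/2}\Big(\int\|Z'\|^2\Big)^{1/2}=o(1).$$
Finally, $Z(\ell_k)-\sqrt n\,e_i^\top\Pi(D(\ell_k))$ has conditional second moment at most $C\|\check D(\ell_k)-D^{(i)}(\ell_k)\|^2=o(1)$. This proves (22).

Let $\pi_k^{(i)}$ be the vector $\pi^{(i)}$ of Section 3, at $\zeta=0$, for
$$(z,u,v)=(\ell_k,\ \ell_kMw_k,\ M^\top Mw_k).$$
For this choice $\pi_0=\ell_kw_k$. Let $\Xi$ have columns $\pi_k^{(i)}/\ell_k-w_k$; it is independent of $e_i$. Combining (18), (21) and (22) yields
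$$\sqrt n\,\big(O\hat Y_i-W^\top m_i\big)=\sqrt n\,W^\top e_i+\sqrt n\,\Xi^\top e_i+o(1), \tag{23}$$
where $W^\top m_i=W^\top V\Lambda U_i$.

**Step 2: the Gaussian limit.** Put $A=\sqrt n\,\Sigma_i^{1/2}W$ and $B=\sqrt n\,\Sigma_i^{1/2}\Xi$, so that the right side of (23) is $A^\top\varepsilon+B^\top\varepsilon+o(1)$. Since $\nu_i=O(n^{-1/2})$, the increment bounds in the proof of Lemma 6 show that the lemma also applies to $\pi^{(i)}$. As $\|\sqrt n\,\Sigma_i^{1/2}\|\le1$, it gives
$$B^\top B=\Omega_i+o(1),\qquad A^\top B=o(1),\qquad\max_{a,k}|B_{ak}|\le n^{-1/3}\ \text{ w.o.p.}$$

Let $\mathcal I$ be the set of rows of $A$ with norm greater than $n^{-1/4}$. Since $\|A\|_F^2\le r$, we have $|\mathcal I|\le r\sqrt n$. These rows of $B$ have total squared norm $o(1)$, so they may be set to zero.

On the remaining coordinates, all coefficients tend to zero uniformly. Conditionally on $B$, Lyapunov's theorem lets us replace those coordinates of $\varepsilon$ by standard Gaussians, both in the joint law of $(A^\top\varepsilon,B^\top\varepsilon)$ and in its marginals. Since $A^\top B=o(1)$, the vector $B^\top\varepsilon$ is asymptotically $N(0,\Omega_i)$ and asymptotically independent of $A^\top\varepsilon$. With (23), this proves the theorem. ∎

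## 8. Proof of Proposition 3

Let $\lambda_1^2=\theta$. Let $U$ be constant on $\lceil\mu^{-2}\rceil=o(n)$ rows and zero elsewhere. Make those rows noiseless, and give the others Gaussian noise with covariance $\sigma^2(I-VV^\top)$. Then $K$ and its off-diagonal part $\Gamma$ are block diagonal. Their signal blocks have norm at most $\theta$.

On the noisy rows, $\|e_i\|^2=\sigma^2d+o(1)$ uniformly. The Marchenko–Pastur law, or the semicircle law when $d/n\to\infty$ [19], shows that the noise block of $\Gamma$ has an eigenvalue at least $\sigma^2(n+2\sqrt{nd})-o(1)$. This exceeds $\theta$. The same holds for $K$, since $K\succeq\Gamma$. So the SVD and diagonal deletion both return vectors supported on the noise block.

HeteroPCA starts from $N_0=\Gamma$. It forms $N_{k+1}$ by adding to $\Gamma$ the diagonal of the best rank-one approximation of $N_k$. Let $s$ be the sign of the eigenvalue of $\Gamma$ of largest modulus, which is almost surely unique.

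Suppose $s(N_k-\Gamma)$ is positive semidefinite and supported on the noise block, as it is for $k=0$. By monotonicity of eigenvalues, the dominant eigenvalue of $N_k$ then has sign $s$ and belongs to the noise block. So the supposition also holds for $k+1$. By induction, every iterate returns a vector orthogonal to $U$. ∎
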